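\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\symrank}{symrank}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}

\title[Isotropy rank \& $\Ric_k>0$]{Isotropy rank and maximal symmetry rank in positive intermediate Ricci curvature}
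\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an effective isometric action of a torus of rank at least $k+10$ on a closed $n$-manifold with positive $k^\mathrm{th}$-intermediate Ricci curvature has a fixed point or a circle orbit.
Hence the symmetry rank of such a manifold is at most the larger of $\lfloor\frac{n+1}{2}\rfloor$ and $k+9$.
For $k\leq\lfloor\frac{n+1}{2}\rfloor-10$, we prove that the simply connected manifolds of maximal symmetry rank are diffeomorphic to spheres or homeomorphic to complex projective spaces.
Products of spheres show that the rank hypothesis and this range of $k$ are optimal up to the additive constant.
\end{abstract}

\maketitle

\section{Introduction}

The intermediate Ricci curvature conditions form a scale that runs from positive sectional curvature to positive Ricci curvature.
For each theorem about positive sectional curvature, one would like to know how far along this scale it remains true.
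In this article we answer that question, up to an additive constant, for the two results on which the study of torus actions in the Grove symmetry program is founded.

\begin{definition}
Let $1\leq k\leq n-1$.
A Riemannian $n$-manifold has \textit{positive $k^\text{th}$-intermediate Ricci curvature}, written $\Ric_k>0$, if $\sum_{i=1}^k\sec(u,e_i)>0$ whenever $u,e_1,\dots,e_k$ are orthonormal.
Its \textit{symmetry rank}, written $\symrank$, is the largest rank of a torus acting on it effectively by isometries.
\end{definition}

Consider first a closed manifold $M^n$ with positive sectional curvature, which is the case $k=1$.
The isotropy rank lemma of Berger \cite{Berger}, Sugahara \cite{Sugahara}, and Grove and Searle \cite{GS} says that every isometric torus action on $M^n$ has a fixed point or a circle orbit.
The maximal symmetry rank theorem \cite{GS} says that $\symrank(M^n)\leq\lfloor\frac{n+1}{2}\rfloor$, with equality only for spheres, lens spaces, and real and complex projective spaces.

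Mouill\'e \cite{Mouille} proved the same bound for $k=2$.
He also classified the simply connected manifolds that attain it, assuming in even dimensions that $n\neq6$ and $b_2\leq 1$.
Kennard and Mouill\'e \cite{KM} strengthened this classification and obtained rigidity results for larger $k$ under further hypotheses.
Our first result allows $k$ to be nearly half the dimension.

\begin{result}\label{result:main}
Let $M^n$ be a closed, connected Riemannian manifold with $\Ric_k>0$ for some $k\leq\lfloor\frac{n+1}{2}\rfloor-10$.
Then
\[
\symrank(M^n)\leq\left\lfloor\frac{n+1}{2}\right\rfloor .
\]
In the case of equality, one of the following holds:
\begin{enumerate}
\item $\pi_1(M^n)$ is cyclic, and the universal cover of $M^n$ is diffeomorphic to $S^n$.
\item $M^n$ is homeomorphic to $\CP^{n/2}$.
\end{enumerate}
\end{result}

In every dimension $n\geq4$, a product of two spheres violates the conclusion for $k=\lfloor\frac{n+1}{2}\rfloor+1$; see Example \ref{ex:product}.

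For arbitrary $k\geq3$, Mouill\'e proved the bound $\symrank(M^n)\leq\lfloor\frac{n+k}{2}\rfloor-1$ in \cite{Mouille}.
This allows the symmetry rank to grow steadily with $k$.
We show that no growth occurs until $k$ is close to $n/2$.

\begin{result}\label{result:bound}
If $M^n$ is a closed, connected Riemannian manifold with $\Ric_k>0$, then
\[
\symrank(M^n)\leq\max\left\{\left\lfloor\frac{n+1}{2}\right\rfloor,\;k+9\right\}.
\]
\end{result}

Both theorems depend on finding small orbits.
For general $k$, the isotropy rank lemma of \cite{Mouille} provides an orbit of dimension at most $k$.
More is known when $k=2$.
Following work of Kennard, Mouill\'e, and Nienhaus \cite{KMN}, it was shown by Douthitt, Kennard, and Komissar \cite{DKK} that a $T^7$-action then has a fixed point if $n$ is even, and that a $T^9$-action has a circle orbit if $n\equiv1\bmod 4$.
Our central result recovers the conclusion of the classical lemma for all $k$ and all $n$, once the rank exceeds $k$ by a fixed amount.

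\begin{result}\label{result:isotropy}
Let $M$ be a closed, connected Riemannian manifold with $\Ric_k>0$.
Every effective isometric action on $M$ of a torus of rank $r\geq k+10$ has a fixed point or a circle orbit.
\end{result}

The hypothesis cannot be weakened to $r\geq k$ for any even $k\geq 4$, or to $r\geq k+2$ when $k=2$; see Examples \ref{ex:product} and \ref{ex:S7}.
Applied to a maximal torus, Theorem \ref{result:isotropy} shows that a compact group of isometries of rank at least $k+10$ has an isotropy group of corank at most one.

The usual way to find small orbits is to pass to smaller and smaller fixed point sets.
This stops in dimension $k$, where the condition $\Ric_k>0$ becomes empty.
We argue instead in the Lie algebra $\ft$ of the torus.
Let $\ell$ be the smallest dimension of an orbit, and let $\fa\subseteq\ft$ be spanned by circles whose fixed point sets are highly connected in $M$.
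The proof of Theorem \ref{result:isotropy} has three steps:
\begin{enumerate}
\item By an argument in equivariant cohomology, $\fa+\ft_y$ has codimension at least $\ell-1$ in $\ft$, for every isotropy algebra $\ft_y$.
\item After a reduction that does not lower the rank, a theorem of Kennard, Wiemeler, and Wilking \cite{KWW2} gives $\dim\fa\geq r-\ell-8$.
By the first step, every isotropy algebra has dimension at most $9$ modulo $\fa$.
\item An extension of Sugahara's second variation argument then shows that $\fa+\ft_y=\ft$ for some $y$. By the first step again, $\ell\leq1$.
\end{enumerate}

The classification in Theorem \ref{result:main} meets a similar difficulty, because Wilking's periodicity lemma \cite{Wilking} gives no information in degrees below $k-1$.
We reach these degrees by applying Smith theory to the complement of a fixed point set of codimension two.

\subsection{Organization}
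Section \ref{sec:examples} contains examples.
In Section \ref{sec:isotropy} we use curvature to show that isotropy algebras span, and in Section \ref{sec:connected} we prove the topological estimate in the first step above.
Theorems \ref{result:bound} and \ref{result:isotropy} are proved in Section \ref{sec:bound}, and Theorem \ref{result:main} in Section \ref{sec:maximal}.

\section{Examples}\label{sec:examples}

The first three examples limit how much our theorems can be improved.

\begin{example}\label{ex:product}
For $2\leq a\leq b$, the product of round spheres $S^a\times S^b$ has $\Ric_{b+1}>0$ and symmetry rank $\lfloor\frac{a+1}{2}\rfloor+\lfloor\frac{b+1}{2}\rfloor$.
Taking $a=\lfloor\frac n2\rfloor$ and $b=\lfloor\frac{n+1}2\rfloor$ shows that Theorem \ref{result:main} is false for $k=\lfloor\frac{n+1}{2}\rfloor+1$.
If $k\geq 4$ is even, then $S^{k-1}\times S^{k-1}$ has $\Ric_k>0$ and an isometric $T^k$-action whose orbits all have dimension at least two.
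\end{example}

\begin{example}\label{ex:S7}
DeVito, Dom\'inguez-V\'azquez, Gonz\'alez-\'Alvaro, and Rodr\'iguez-V\'azquez \cite{DDGR} found a homogeneous metric with $\Ric_2>0$ on $S^7\times S^7=\mathsf{Spin}(8)/\mathsf{G}_2$.
All orbits of the maximal torus $T^4\subset\mathsf{Spin}(8)$ have dimension at least two.
So the best constant in Theorem \ref{result:isotropy} lies between $3$ and $10$.
\end{example}

\begin{example}
Reiser \cite{Reiser} constructed closed manifolds with $\Ric_{n-1}>0$ and symmetry rank $n-2$ in all dimensions $n\geq4$.
Thus Theorem \ref{result:bound}, which is exact for $k\leq\lfloor\frac{n+1}2\rfloor-9$, is correct up to an additive constant both for $k$ near $n/2$ and for $k=n-1$.
We do not know whether this remains so in between.
\end{example}

The last example shows that Theorem \ref{result:isotropy} does not follow from the connectivity of fixed point sets alone.

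\begin{example}
Let $T^1\times T^{j+1}$ act on $S^3\times S^{2j+1}$ by the Hopf action on the first factor and the standard action on the second.
The fixed point sets are as highly connected as $\Ric_3>0$ would require, the rank is arbitrarily large, and all orbits have dimension at least two.
However, the isotropy algebras lie in a hyperplane, so Proposition \ref{prop:span} below rules out an invariant metric with $\Ric_k>0$ for $k\leq j+1$.
\end{example}

\section{Isotropy algebras of torus actions}\label{sec:isotropy}

We begin with notation.
Let a torus $T$ of rank $r$, with Lie algebra $\ft$, act isometrically on a closed, connected manifold $M$.
The action is \textit{almost effective} if its kernel is finite.
We write $a^*$ for the Killing field of $a\in\ft$, and $T_x$ and $\ft_x$ for the isotropy group and algebra at $x$.
Only finitely many subspaces $\ft_x$ occur.
The \textit{weights at $x$} are the nonzero weights of $\ft_x$ on the tangent space $T_xM$.
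For an almost effective action they span $\ft_x^*$.

For a closed subgroup $K\subseteq T_x$, let $M^K_x$ be the component through $x$ of the fixed point set $M^K$.
It is $T$-invariant and totally geodesic, so it inherits $\Ric_k>0$ from $M$ if its dimension exceeds $k$.
If $K$ is connected, then $M_x^K$ has even codimension and orientable normal bundle.

A map is \textit{$j$-connected} if it induces isomorphisms on $\pi_i$ for $i<j$ and a surjection on $\pi_j$.
We will use two known consequences of $\Ric_k>0$.

\begin{theorem}\label{thm:conn}
Let $M^n$ be closed and connected with $\Ric_k>0$.
\begin{enumerate}
\item \textup{(Wilking \cite[Remark 2.4]{Wilking})} The inclusion of a closed, embedded, totally geodesic submanifold of codimension $d$ is $(n-2d+2-k)$-connected.
\item \textup{(Kenmotsu--Xia \cite{KX})} Two closed totally geodesic submanifolds intersect if the sum of their dimensions is at least $n+k-1$.
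\end{enumerate}
\end{theorem}

Mouill\'e \cite{Mouille}, following Sugahara \cite{Sugahara}, showed that some isotropy algebra is nonzero if $r\geq k+1$.
We minimize the same function, but we allow singular orbits and obtain a stronger conclusion.

\begin{proposition}\label{prop:span}
Let $M$ be closed and connected with $\Ric_k>0$, and let a torus $T$ of rank $r\geq k+1$ act isometrically and almost effectively.
Then the isotropy algebras $\ft_x$, for $x\in M$, span $\ft$.
\end{proposition}

\begin{proof}
Suppose a nonzero $\lambda\in\ft^*$ vanishes on every $\ft_x$.
Then $\{a^*(x):\lambda(a)=1\}$ is an affine subspace of $T_xM$ that misses the origin.
Let $\mu(x)>0$ be its distance from the origin.

We first check that the $T$-invariant function $\mu$ is lower semicontinuous.
Fix $p\in M$, a complement $\mathfrak m$ to $\ft_p$ in $\ft$, and a slice $\Sigma$ at $p$, obtained by exponentiating a small ball in the normal space of the orbit.
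For $x\in\Sigma$, let $P_x$ be the orthogonal projection onto $(T_x\Sigma)^\perp$.
Given $a$ with $\lambda(a)=1$, write $a=a_1+a_2$ with $a_1\in\mathfrak m$ and $a_2\in\ft_p$.
Then $\lambda(a_1)=1$, and $a_2^*$ is tangent to $\Sigma$.
As $x\to p$ in $\Sigma$, the linear maps $a_1\mapsto P_xa_1^*(x)$ converge to the injective map $a_1\mapsto a_1^*(p)$.
Hence, uniformly in $a$,
\[
|a^*(x)|\geq|P_xa_1^*(x)|\geq(1-o(1))\,|a_1^*(p)|\geq(1-o(1))\,\mu(p).
\]
This proves semicontinuity.

It follows that the function $\frac12|a^*(x)|^2$ on $M\times\{\lambda=1\}$ attains a positive minimum at some pair $(p,a)$.
Put $X=a^*$ and $j=\dim\ft_p$, and let $E_0\subseteq T_pM$ be the zero weight space of $\ft_p$.
The skew-symmetric endomorphism $\nabla X$ of $T_pM$ commutes with the action of $\ft_p$.
It therefore preserves $E_0$, and it is skew-Hermitian on each of the other weight spaces.
Choose $j$ linearly independent weights, and in each of their weight spaces choose a complex eigenline $L_i$ of $\nabla X$.
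Adding an element of $\ft_p$ to $a$ changes neither $\lambda(a)$ nor $X(p)$, and it can shift the $j$ eigenvalues by any imaginary amounts.
So we may assume that $\nabla X$ vanishes on $L_1\oplus\dots\oplus L_j$.

Let $\mathcal Y=\{b^*(p):b\in\ker\lambda\}$.
This is a subspace of $E_0$ of dimension $r-1-j$.
The first variation at $(p,a)$ shows that $\mathcal Y$ and the image of $\nabla X$ are orthogonal to $X(p)\in E_0$.
Thus $\nabla X$ induces a linear map
\[
E_0\longrightarrow\big(E_0\cap X(p)^\perp\big)/\mathcal Y,
\]
whose kernel has dimension at least $\dim\mathcal Y+1=r-j$.
Adding the lines $L_i$, we find that $E=\{v\in T_pM:\nabla_vX\in\mathcal Y\}$ satisfies
\[
\dim E\geq(r-j)+2j\geq k+1 .
\]

Given $v\in E$, choose $b\in\ker\lambda$ so that $Y=b^*$ satisfies $Y(p)=-\nabla_vX$.
Since $X$ and $Y$ are commuting Killing fields,
\[
\langle X,\nabla_vY\rangle=-\langle v,\nabla_XY\rangle=-\langle v,\nabla_YX\rangle=\langle\nabla_vX,Y\rangle .
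\]
Also, $X$ is a Jacobi field along $t\mapsto\exp_p(tv)$.
The second variation along the curve $t\mapsto(\exp_p(tv),a+tb)$ therefore gives
\begin{align*}
0&\leq|\nabla_vX+Y|^2-\langle R(X,v)v,X\rangle+2\langle X,\nabla_vY\rangle\\
&=-\langle R(X,v)v,X\rangle-2|\nabla_vX|^2 .
\end{align*}
Hence $\sec(X,v)\leq0$ for all nonzero $v\in E\cap X(p)^\perp$.
This space has dimension at least $k$, which contradicts $\Ric_k>0$.
\end{proof}

Applying Proposition \ref{prop:span} to a suitable fixed point set gives a relative version.

\begin{corollary}\label{cor:relative}
Let $M$ be closed and connected with $\Ric_k>0$, and let a torus $T$ of rank $r$ act isometrically and almost effectively.
Let $\fa\subseteq\ft$ be a subspace, and let $y$ be a point at which $m=\dim\big((\fa+\ft_y)/\fa\big)$ is maximal.
If $r-m\geq k+1$, then $\fa+\ft_y=\ft$.
\end{corollary}

\begin{proof}
Choose a basis $\alpha_1,\dots,\alpha_j$ of $\ft_y^*$ consisting of weights at $y$, and let $b_1,\dots,b_j$ be the dual basis.
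After reordering, $b_1,\dots,b_m$ project to a basis of $(\fa+\ft_y)/\fa$.
Their span $\fb$ is rational, so it is the Lie algebra of a subtorus $B$.
Set $N=M^B_y$.

The space $T_yN$ contains the weight spaces of $\alpha_{m+1},\dots,\alpha_j$.
So an element of $\ft$ whose Killing field vanishes on $N$ lies in $\ft_y\cap\bigcap_{i>m}\ker\alpha_i=\fb$.
Thus $T/B$ acts almost effectively on $N$.
In particular $\dim N\geq r-m\geq k+1$, and Proposition \ref{prop:span} shows that the subspaces $\ft_z/\fb$, for $z\in N$, span $\ft/\fb$.

For $z\in N$ we have $\fa+\ft_z\supseteq\fa+\fb=\fa+\ft_y$, and equality holds because $m$ is maximal.
All these $\ft_z$ therefore lie in $\fa+\ft_y$, which must equal $\ft$.
\end{proof}

The case $\fa=0$ of Corollary \ref{cor:relative} is Mouill\'e's result that some orbit has dimension at most $k$.

\section{Highly connected fixed point sets}\label{sec:connected}

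This section does not involve curvature, and cohomology has rational coefficients.
The idea is that multiplying an action by a homomorphism into a circle $C$ does not change the action on $M^C$.
If $M^C$ is highly connected in $M$, then the equivariant cohomology in low degrees does not change either.
In this way we can compare an almost free action with one that has a fixed point.

\begin{proposition}\label{prop:topological}
Let a torus $T$ of rank $r$ act smoothly on a closed, connected, oriented manifold $M^n$, and let $\ell$ be the smallest dimension of an orbit.
Let $D$ be an integer with
\[
2D\geq n-\ell+2 .
\]
Suppose $C_1,\dots,C_h\subseteq T$ are circles, with $h\geq1$, and each $M^{C_i}$ has a component $N_i\neq M$ whose inclusion into $M$ is $D$-connected.
If $\fa$ is the sum of the Lie algebras $\fc_i$ of these circles, then
\[
\dim(\fa+\ft_y)\leq r-\ell+1\qquad\text{for all }y\in M.
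\]
\end{proposition}

\begin{proof}
There are finitely many isotropy algebras, each of codimension at least $\ell$.
So there is a subtorus $S$ of rank $\ell$ whose Lie algebra $\fs$ meets each of them trivially; that is, $S$ acts almost freely.
Suppose $\dim(\fa+\ft_y)\geq r-\ell+2$.
Then the rational subspace $\fs\cap(\fa+\ft_y)$ contains the Lie algebra $\fp$ of a two-dimensional subtorus $P\subseteq S$.

We first construct a surjection from $H_S^*(M)$ to $H^*(BP)$ in degrees below $D$.
Choose rational linear maps $\chi_i:\fs\to\fc_i$ such that
\[
v+\chi_1(v)+\dots+\chi_h(v)\in\ft_y\qquad\text{for all }v\in\fp .
\]
For a suitable positive integer $\nu$, the maps $v\mapsto\nu\big(v+\chi_1(v)+\dots+\chi_i(v)\big)$ integrate to homomorphisms $\rho_i:S\to T$ for $0\leq i\leq h$.
Let $R_i^*$ be the equivariant cohomology of $M$ for the action of $S$ through $\rho_i$.
The action through $\rho_0$ is almost free, and $\rho_h(P)$ fixes $y$.

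The actions through $\rho_{i-1}$ and $\rho_i$ agree on $N_i$.
A $D$-connected equivariant map induces a $D$-connected map of Borel constructions.
So restriction to $N_i$ gives isomorphisms
\[
R_{i-1}^j\cong H_S^j(N_i)\cong R_i^j\qquad\text{for }j<D .
\]
We compose these and then restrict to the subgroup $P$ and the point $y$.
This yields maps
\[
\varphi:R_0^j\longrightarrow H^j(BP)\qquad\text{for }j<D .
\]
In these degrees, $\varphi$ preserves products and extends the restriction $H^*(BS)\to H^*(BP)$.
In particular, $\varphi$ is surjective.

Next we apply the argument of Wilking's periodicity lemma \cite[Lemma 2.2]{Wilking} in the orbit space.
Let $q=n-\ell$, and let $d>0$ be the codimension of $N_1$.
The quotients $Q=M/S$ and $Q'=N_1/S$ are closed orientable orbifolds of dimensions $q$ and $q-d$, so they satisfy rational Poincar\'e duality.
We have $R_0^*=H^*(Q)$ and $H_S^*(N_1)=H^*(Q')$.
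Hence the restriction $\iota^*:H^j(Q)\to H^j(Q')$ is surjective for $j<D$ and injective for $j\leq D$.

Let $j\geq0$ be the even one of the numbers $D-2$ and $D-1$.
Then $q-j\leq q-D+2\leq D$.
The Gysin map $\iota_!:H^{j-d}(Q')\to H^j(Q)$ is the transpose of $\iota^*$ in degree $q-j$, so it is surjective.
Put $e=\iota_!(1)\in H^d(Q)$.
Since $\iota_!\iota^*z=ze$ and $\iota^*$ is surjective in degree $j-d$, we obtain
\[
R_0^j=e\cdot R_0^{j-d}.
\]
Applying $\varphi$ gives $\dim H^j(BP)\leq\dim H^{j-d}(BP)$, where the right side is zero if $j<d$.
This is impossible, because $j$ is even and $H^*(BP)$ is a polynomial ring in two generators of degree two.
\end{proof}

\section{Symmetry rank bound}\label{sec:bound}

To use Proposition \ref{prop:topological}, we need many circles with large fixed point sets.
We find them after reducing to actions with connected isotropy groups.
This reduction is due to Kennard, Wiemeler, and Wilking \cite{KWW1}, and we include its short proof.

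\begin{lemma}\label{lem:connectedisotropy}
Let a torus $T$ act effectively and isometrically on a closed, connected manifold $M$, and suppose no isotropy group is finite and nontrivial.
Then all isotropy groups are connected.
\end{lemma}

\begin{proof}
Let $j=\dim T_x$.
The representation of $T_x$ on $T_xM$ contains complex lines $L_1,\dots,L_j$ whose characters $\chi_1,\dots,\chi_j$ have linearly independent differentials.
Choose short nonzero vectors $u_i\in L_i$.
They are normal to the orbit, so by the slice theorem the isotropy group of $\exp_x(u_1+\dots+u_j)$ is $\bigcap_i\ker\chi_i$.
This group is finite and hence trivial.
Thus $T_x$ embeds in $(S^1)^j$, and since the dimensions agree, $T_x\cong(S^1)^j$.
\end{proof}

The next statement is the rank nine case of the cogirth bound for regular matroids in \cite{KWW2}, in its formulation for torus representations.

\begin{theorem}[Kennard--Wiemeler--Wilking \cite{KWW2}]\label{thm:KWW}
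Let $V$ be a faithful real representation of $T^9$ in which every isotropy group is connected.
Then there is a circle $C\subset T^9$ with $\codim V^C\leq\frac14\dim V$.
\end{theorem}

We apply Theorem \ref{thm:KWW} to many different subtori of one isotropy group.
Each time we first discard the lines on which the subtorus acts trivially.
This improves the estimate enough to absorb the term $-k$ in Theorem \ref{thm:conn}.

\begin{lemma}\label{lem:circles}
Let a torus $T$ of rank $r$ act effectively and isometrically on a closed, connected manifold $M^n$, with connected isotropy groups.
Suppose the orbit through $x$ has dimension $\ell$, and $s=r-\ell\geq9$.
Let $\fa\subseteq\ft_x$ be spanned by the Lie algebras of those circles $C\subseteq T_x$ for which
\[
4\codim M^C_x\leq n+\ell-2r+18 .
\]
Then $\dim\fa\geq s-8$.
\end{lemma}

\begin{proof}
Let $V$ be the normal space of the orbit at $x$, so $\dim V=n-\ell$.
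Choose invariant complex lines $L_1,\dots,L_s\subseteq V$ with linearly independent characters $\chi_1,\dots,\chi_s$.
By the proof of Lemma \ref{lem:connectedisotropy}, these characters identify $T_x$ with $(S^1)^s$.
For a set $J\subseteq\{1,\dots,s\}$ with nine elements, define
\[
H_J=\bigcap_{i\notin J}\ker\chi_i\cong T^9,
\qquad
V_J=V\cap\Big(\bigoplus_{i\notin J}L_i\Big)^{\perp}.
\]
Then $H_J$ acts faithfully on $V_J$ and trivially on its orthogonal complement in $T_xM$, and
\[
\dim V_J=n-\ell-2(s-9)=n+\ell-2r+18 .
\]
Fix nonzero vectors $u_i\in L_i$.
The isotropy group of $H_J$ at $v\in V_J$ equals the isotropy group of $T_x$ at $v+\sum_{i\notin J}u_i$.
By the slice theorem, this is an isotropy group of the action on $M$, so it is connected.
Theorem \ref{thm:KWW} now shows that $\fa$ meets the Lie algebra of $H_J$ nontrivially.

If $\fa$ had codimension at least nine in $\ft_x$, then some nine coordinate vectors would be linearly independent modulo $\fa$.
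We have just shown that this does not happen.
\end{proof}

We can now prove Theorem \ref{result:isotropy}, in the following form.

\begin{theorem}\label{thm:isotropy}
Let $M^n$ be closed and connected with $\Ric_k>0$, and let a torus $T$ of rank $r\geq k+10$ act effectively and isometrically.
Then the smallest dimension $\ell$ of an orbit is at most one.
\end{theorem}

\begin{proof}
Fix $k$ and $r$, and suppose $M^n$ is a counterexample of least dimension.
The action lifts to the orientation cover, so we may assume that $M$ is oriented.

Suppose some $T_x$ is finite and nontrivial.
Then $N=M_x^{T_x}$ is a proper submanifold that contains an orbit of dimension $r>k$.
So $N$ has $\Ric_k>0$, and a quotient of $T$ by a finite group acts effectively on $N$ with all orbits of dimension at least two.
This contradicts the minimality of $n$.
By Lemma \ref{lem:connectedisotropy}, all isotropy groups are therefore connected.

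Choose $x$ on an orbit of dimension $\ell$.
Corollary \ref{cor:relative}, applied to the zero subspace, gives $\ell\leq k$, so $s=r-\ell\geq10$.
Let $\fa$ be the subspace from Lemma \ref{lem:circles}, so that
\begin{equation}\label{eq:lower}
\dim\fa\geq s-8>0 .
\end{equation}
Let $C$ be one of the circles that define $\fa$, and let $d=\codim M^C_x$, which is positive.
By Theorem \ref{thm:conn}, the inclusion $M^C_x\hookrightarrow M$ is $(n-2d+2-k)$-connected, and
\begin{align*}
2(n-2d+2-k)&\geq2n-(n+\ell-2r+18)+4-2k\\
&=n-\ell+2(r-k)-14\;\geq\;n-\ell+2 .
\end{align*}
Thus Proposition \ref{prop:topological} applies, and
\begin{equation}\label{eq:upper}
\dim(\fa+\ft_y)\leq s+1\qquad\text{for all }y\in M .
\end{equation}

By \eqref{eq:lower} and \eqref{eq:upper}, we have $\dim\big((\fa+\ft_y)/\fa\big)\leq9$ for all $y$.
Since $r-9\geq k+1$, Corollary \ref{cor:relative} provides a point $y$ with $\fa+\ft_y=\ft$.
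Now \eqref{eq:upper} reads $r\leq s+1$.
So $\ell\leq1$, and $M$ is not a counterexample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result:bound}]
Suppose a torus of rank $r\geq k+10$ acts effectively and isometrically.
By Theorem \ref{thm:isotropy}, it has an orbit of dimension $\ell\leq1$.
The isotropy group has rank $r-\ell$ and acts faithfully on the normal space of this orbit.
Hence $2(r-\ell)\leq n-\ell$, so $2r\leq n+1$.
\end{proof}

\begin{question}
Does every closed, connected $n$-manifold with $\Ric_k>0$ have symmetry rank at most $\max\{\lfloor\frac{n+1}{2}\rfloor,k\}$?
\end{question}

\section{$\Ric_k>0$ with maximal symmetry rank}\label{sec:maximal}

In this section we prove Theorem \ref{result:main}.
Homology and cohomology have integer coefficients.
The main step is the following.

\begin{theorem}\label{thm:maximal}
Let $M^n$ be closed and simply connected with $\Ric_k>0$, where $2k\leq n-5$.
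Suppose a torus $T$ of rank $r=\lfloor\frac{n+1}{2}\rfloor$ acts effectively and isometrically with a fixed point or a circle orbit.
Then $M^n$ is diffeomorphic to $S^n$ or homeomorphic to $\CP^{n/2}$.
\end{theorem}

We keep these hypotheses until Section \ref{sec:pi1}.
Let $x$ lie on an orbit of smallest dimension $\ell\leq 1$, and set
\[
s=r-\ell,\qquad f=n-2s .
\]
If $n$ is odd, then $\ell=1$ and $f=1$.
If $n$ is even, then $f=2\ell\in\{0,2\}$.
The number of weights at $x$, counted with complex multiplicity, lies between $s$ and $(n-\ell)/2$.
In every case it therefore equals $s$, and the weights $\alpha_1,\dots,\alpha_s$ form a basis of $\ft_x^*$.

Let $C_1,\dots,C_s$ be the circles tangent to the dual basis.
For $I\subseteq\{1,\dots,s\}$, define
\[
C_I=\prod_{i\in I}C_i,\qquad N_I=M^{C_I}_x .
\]
Each $N_I$ is orientable and has dimension $n-2|I|$.
We abbreviate $N_{\{i\}}$ to $N_i$ and $N_{\{i,j\}}$ to $N_{ij}$.
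By Theorem \ref{thm:conn}, the inclusion $N_i\hookrightarrow M$ is $(n-2-k)$-connected, and $N_{ij}\hookrightarrow N_i$ is $(n-4-k)$-connected for $j\neq i$.
In particular, $N_i$ is simply connected.

\subsection{Complements of fixed point sets}

The next lemma applies even when $\dim N_I\leq k$, where $N_I$ inherits no curvature condition.

\begin{lemma}\label{lem:complement}
If $i\notin I$, then the inclusion $N_I\setminus N_i\hookrightarrow M\setminus N_i$ induces an isomorphism in homology.
\end{lemma}

\begin{proof}
Put $V=M\setminus N_i$.
We first treat $I=\{j\}$, and we write $V'=N_j\setminus N_i$.
The components of $N_i\cap N_j$ are fixed point components of the nontrivial action of $C_i$ on $N_j$, and they have codimension at most two in $N_j$.
So their codimension is exactly two, and the intersection is transverse.
It is connected by Theorem \ref{thm:conn}(2) applied in $N_j$.
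Thus $N_i\cap N_j=N_{ij}$.

By Lefschetz duality, for $t\geq k+2$ we have
\[
H_t(V)\cong H^{n-t}(M,N_i)=0,\qquad H_t(V')\cong H^{n-2-t}(N_j,N_{ij})=0 .
\]
For the remaining degrees, we compare the exact sequences of the pairs $(N_j,V')$ and $(M,V)$.
By transversality, the Thom isomorphisms identify $H_t(N_j,V')\to H_t(M,V)$ with $H_{t-2}(N_{ij})\to H_{t-2}(N_i)$.
Both this map and $H_t(N_j)\to H_t(M)$ are isomorphisms for $t\leq n-3-k$.
By the five lemma, $H_t(V')\to H_t(V)$ is an isomorphism for $t\leq n-4-k$.
Since $n-4-k\geq k+1$, we conclude that $H_*(V,V')=0$.

The spaces $V$ and $V'$ are interiors of compact $T$-manifolds, obtained by removing a tubular neighborhood of $N_i$.
By Smith theory, if a torus $K$ acts on such a pair $(X,Y)$ and $H_*(X,Y)=0$, then $H_*(X^K,Y^K)=0$; see \cite[Chapter III]{Bredon}.
Taking $K=C_j$ shows that $V^{C_j}$ is connected, so it equals $V'$.
Taking $K=C_J$ for any $J$ then shows that $V^{C_{J\cup\{j\}}}\hookrightarrow V^{C_J}$ is a homology isomorphism.
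This holds for every $j\neq i$, so by induction $V^{C_I}\hookrightarrow V$ is a homology isomorphism whenever $i\notin I$.
In particular $V^{C_I}$ is connected, and hence it equals its nonempty open and closed subset $N_I\setminus N_i$.
\end{proof}

If $I$ consists of all indices except $i$, then $N_I\setminus N_i$ is a connected open manifold of dimension $f+2$.
Its homology and cohomology vanish in degrees at least $f+2$.
By Lemma \ref{lem:complement}, the same is true of $N_I\setminus N_i$ for every $I$ with $i\notin I$, including $M\setminus N_i$.
Lefschetz duality gives
\begin{equation}\label{eq:relative}
H^t(N_I,N_I\cap N_i)=0\qquad\text{for } i\notin I\text{ and }t\leq\dim N_I-f-2 .
\end{equation}

Let $e_i\in H^2(M)$ be the Poincar\'e dual of $N_i$.
Multiplication by $e_i$ is the composition of the restriction $H^{t-2}(M)\to H^{t-2}(N_i)$ with the Gysin map $H^{t-2}(N_i)\to H^t(M)$.
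The restriction is surjective for $t\leq n-f-1$ by \eqref{eq:relative}.
The Gysin map is surjective for $t\geq f+2$, because then $H^t(M\setminus N_i)=0$.
Therefore
\begin{equation}\label{eq:periodic}
H^t(M)=e_i\cdot H^{t-2}(M)\qquad\text{for }f+2\leq t\leq n-f-1 .
\end{equation}
The ranges in \eqref{eq:relative} and \eqref{eq:periodic} no longer depend on $k$.

\subsection{Odd dimensions}

As in \cite{Mouille}, we recognize standard spheres by a result of Montgomery and Yang.

\begin{lemma}[{\cite[Proposition 3]{MY}}]\label{lem:MY}
A homotopy sphere of dimension $n\geq7$ is diffeomorphic to $S^n$ if it has a smooth circle action whose fixed point set is simply connected and of codimension two.
\end{lemma}

If our manifold $M$ is a homotopy sphere, then $M^{C_1}$ is a homology sphere, so it equals $N_1$.
Lemma \ref{lem:MY} then shows that $M$ is diffeomorphic to $S^n$.

\begin{proof}[Proof of Theorem \ref{thm:maximal} for odd $n$]
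Here $f=1$.
Since $H^1(M)=0$, equation \eqref{eq:periodic} gives $H^t(M)=0$ for odd $t\leq n-2$.
In particular $H_2(M)\cong H^{n-2}(M)=0$, so $H^2(M)=0$.
Now \eqref{eq:periodic} gives $H^t(M)=0$ for even $t$ with $2\leq t\leq n-3$.
Finally, $H^{n-1}(M)\cong H_1(M)=0$.
So $M$ is a homotopy sphere, and hence it is diffeomorphic to $S^n$.
\end{proof}

\subsection{Even dimensions}

For complex projective spaces, we use the following consequence of Sullivan's classification by splitting invariants.

\begin{lemma}[{Sullivan; see \cite[Section 14C]{Wall}}]\label{lem:Sullivan}
Let $F:M\to\CP^r$, with $r\geq3$, be a homotopy equivalence from a closed smooth manifold, transverse to the standard subspaces $\CP^j$.
If the surgery obstructions of the normal maps $F^{-1}(\CP^j)\to\CP^j$ vanish for $1\leq j\leq r-1$, then $M$ is homeomorphic to $\CP^r$.
\end{lemma}

These obstructions are given by signatures and Kervaire invariants.
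They vanish when the maps induce isomorphisms in integral cohomology.

\begin{proof}[Proof of Theorem \ref{thm:maximal} for even $n$]
Suppose first that $\ell=1$, so $f=2$.
If $\dim N_I\geq6$ and $i\notin I$, then \eqref{eq:relative} holds for $t\leq2$.
So $N_I\cap N_i$ is connected, it equals $N_{I\cup\{i\}}$, and it has the same first cohomology as $N_I$.
Starting from $M$, we reach a four-dimensional $N_I$ with $H^1(N_I)=0$.
Its Euler characteristic is positive, so $T$ has a fixed point in it.
This contradicts $\ell=1$.

Thus $\ell=f=0$ and $s=r$.
If $I$ consists of all indices except $i$, then $N_I$ is an orientable surface on which $C_i$ acts nontrivially with a fixed point.
So it is a two-sphere, and it meets $N_i$ in one or two points.
By Lemma \ref{lem:complement}, $M\setminus N_i$ has the homology of a point or of a circle.

Suppose it has the homology of a circle for some $i$.
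In the exact sequence
\[
H_2(M)\longrightarrow H_2(M,M\setminus N_i)\cong\Z\longrightarrow H_1(M\setminus N_i)\cong\Z\longrightarrow0,
\]
the first map is evaluation of $e_i$, and it must vanish.
So $e_i=0$.
By \eqref{eq:periodic}, $M$ is a homotopy sphere, and hence it is diffeomorphic to $S^n$.

Otherwise, $N_I\setminus N_i$ is acyclic whenever $i\notin I$.
Then $H^t(N_I,N_I\cap N_i)=0$ for all $t<\dim N_I$.
By induction on $|I|$, we get
\begin{equation}\label{eq:faces}
N_I=\bigcap_{i\in I}N_i,\qquad\text{and}\qquad H^t(M)\xrightarrow{\ \cong\ }H^t(N_I)\quad\text{for }t\leq\dim N_I .
\end{equation}
In particular, $N_1\cap\dots\cap N_r=\{x\}$.
The Gysin maps $H^{t-2}(N_i)\to H^t(M)$ are isomorphisms for $t\geq2$, so $H^*(M)=\Z[e_i]/(e_i^{r+1})$.
We orient the $N_i$ so that all the $e_i$ equal one generator $e$.

Let $L$ be the complex line bundle with first Chern class $e$.
For $1\leq i\leq r$, it has a section $\sigma_i$ that is transverse to zero and vanishes exactly on $N_i$.
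Choose also a section $\sigma_0$ with $\sigma_0(x)\neq0$.
These $r+1$ sections have no common zero, so they define a map
\[
F=[\sigma_0:\dots:\sigma_r]:M\longrightarrow\CP^r .
\]
It pulls the hyperplane class back to $e$, so it is a homotopy equivalence.
For $I=\{j+1,\dots,r\}$, we have $F^{-1}(\CP^j)=N_I$.
At $z\in N_I$, the common kernel of the derivatives of the $\sigma_i$ with $i\in I$ is $\bigcap_{i\in I}T_zN_i=T_zN_I$, which has codimension $2|I|$.
So $F$ is transverse to $\CP^j$.
By \eqref{eq:faces}, the map $N_I\to\CP^j$ induces an isomorphism in cohomology.
Lemma \ref{lem:Sullivan} now shows that $M$ is homeomorphic to $\CP^r$.
\end{proof}

\subsection{Fundamental groups}\label{sec:pi1}

It remains to pass from the universal cover to the manifold itself.

\begin{proof}[Proof of Theorem \ref{result:main}]
The bound follows from Theorem \ref{result:bound}.
Suppose a torus of rank $r=\lfloor\frac{n+1}{2}\rfloor$ acts effectively and isometrically on $M$.
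The Ricci curvature is positive, so $\Gamma=\pi_1(M)$ is finite.
A finite covering torus acts effectively and isometrically on the universal cover $\widetilde M$, and it commutes with $\Gamma$ \cite[Section I.9]{Bredon}.
We have $r\geq k+10$ and $2k\leq n-19$.
By Theorems \ref{thm:isotropy} and \ref{thm:maximal}, $\widetilde M$ is diffeomorphic to $S^n$ or homeomorphic to $\CP^{n/2}$.
We use the notation of this section for $\widetilde M$.

If $n$ is odd, then the fixed point set of $C_1\cdots C_s$ in the sphere $\widetilde M$ is a homology sphere of dimension $f=1$.
The group $\Gamma$ acts freely on this circle, so it is cyclic.
If $n$ is even and $\widetilde M$ is a sphere, then $|\Gamma|$ divides $\chi(\widetilde M)=2$.
In the remaining case, $\Gamma$ permutes the components of $\widetilde M^{C_i}$, and by Theorem \ref{thm:conn}(2) only one of them has codimension two.
So $\Gamma$ preserves each $N_i$, and it fixes the single point of $N_1\cap\dots\cap N_r$.
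Since $\Gamma$ acts freely, it is trivial.
\end{proof}

\begin{thebibliography}{KWW22}

\bibitem[Ber66]{Berger}
M.~Berger, \emph{Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{263} (1966).

\bibitem[Bre72]{Bredon}
G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[DDGR]{DDGR}
J.~DeVito, M.~Dom\'inguez-V\'azquez, D.~Gonz\'alez-\'Alvaro, and A.~Rodr\'iguez-V\'azquez, \emph{Positive $\Ric_2$ curvature on products of spheres and their quotients via intermediate fatness}, preprint, 2024.

\bibitem[DKK26]{DKK}
J.~D. Douthitt, L.~Kennard, and J.~Komissar, \emph{Weighted coloop splittings in rank six}, arXiv:2609.37778.

\bibitem[GS94]{GS}
K.~Grove and C.~Searle, \emph{Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra \textbf{91} (1994).

\bibitem[KX96]{KX}
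K.~Kenmotsu and C.~Xia, \emph{Hadamard--Frankel type theorems for manifolds with partially positive curvature}, Pacific J. Math. \textbf{176} (1996).

\bibitem[KM24]{KM}
L.~Kennard and L.~Mouill\'e, \emph{Positive intermediate Ricci curvature with maximal symmetry rank}, J. Geom. Anal. \textbf{34} (2024).

\bibitem[KMN25]{KMN}
L.~Kennard, L.~Mouill\'e, and J.~Nienhaus, \emph{On Hopf's conjecture and positive second intermediate Ricci curvature}, preprint, 2025.

\bibitem[KWW21]{KWW1}
L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem[KWW22]{KWW2}
L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Positive curvature, torus symmetry, and matroids}, arXiv:2212.08152.

\bibitem[MY67]{MY}
D.~Montgomery and C.~T. Yang, \emph{Differentiable transformation groups on homotopy spheres}, Michigan Math. J. \textbf{14} (1967).

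\bibitem[Mou22]{Mouille}
L.~Mouill\'e, \emph{Torus actions on manifolds with positive intermediate Ricci curvature}, J. Lond. Math. Soc. (2) \textbf{106} (2022).

\bibitem[Rei24]{Reiser}
P.~Reiser, \emph{Positive Ricci curvature on twisted suspensions}, Int. Math. Res. Not. IMRN (2024).

\bibitem[Sug82]{Sugahara}
K.~Sugahara, \emph{The isometry group and the diameter of a Riemannian manifold with positive curvature}, Math. Japon. \textbf{27} (1982).

\bibitem[Wal99]{Wall}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, American Mathematical Society, 1999.

\bibitem[Wil03]{Wilking}
B.~Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. \textbf{191} (2003).

\end{thebibliography}

\end{document}
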